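\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{claim}{Claim}

\title{Coarse realization of manifolds as leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
It is proved that the large scale geometry of a leaf detects the transverse regularity of its foliation, whatever the codimension. Every manifold of bounded geometry is coarsely quasi-isometric to a leaf of a transversely H\"older foliation of a closed $4$-manifold. For transversely Lipschitz foliations of closed manifolds, such a realization exists for all manifolds of polynomial growth, and it fails under every superpolynomial bound on the growth. For $C^1$ foliations, it fails already with quadratic growth. Moreover the leaves of transversely Lipschitz foliations have finite twin-width. As a consequence, in every dimension $\ge4$, there is a closed aspherical manifold whose universal covering cannot be coarsely embedded in any such leaf.
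\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a complete connected Riemannian manifold of bounded geometry. It is said that $M$ has \emph{growth $O(g)$} if $\vol B(x,r)\le Cg(r)$ for some $C$, all $x\in M$ and all $r\ge1$. If $g$ can be taken to be a polynomial, then $M$ has \emph{polynomial growth}. The realization problem asks when $M$ is a leaf of a foliation of a closed manifold \cite{Sondow,PS}. \'Alvarez L\'opez, Barral Lij\'o and Candel studied its version for compact foliated spaces by means of a universal space \cite{ABC}. It was later shown that this version has no obstruction: $M$ is always isometric to a leaf of a compact foliated space \cite{AB}. So any restriction on the leaves of a foliation has to come from its finite dimensional transverse structure. We look for restrictions that are invariant under the following equivalence, which is the natural one for leaves because their holonomy pseudogroup determines them only up to it \cite{AC}.

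\begin{defn}
A map $f$ between metric spaces is a \emph{coarse embedding} if
\[
a(d(x,y))\le d(f(x),f(y))\le b(d(x,y))
\]
for some non-decreasing functions $a$ and $b$ that tend to $\infty$. It is a \emph{coarse quasi-isometry} if moreover $a$ and $b$ can be taken to be affine and the image of $f$ is a net.
\end{defn}

Non-leaves in codimension one were constructed in \cite{Ghys,INTT,Schweitzer,Schmidt}. In arbitrary codimension, the known obstruction is the entropy of Attie and Hurder \cite{AH}, used also by Zeghib \cite{Zeghib}. These works identify manifolds with leaves by homeomorphisms or diffeomorphisms. A coarse quasi-isometry forgets the topology and even the dimension, and we know of no earlier example of a manifold of bounded geometry that is not coarsely quasi-isometric to a leaf of a smooth foliation. Our first result shows that there is no example below the Lipschitz class.

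\begin{thm}\label{t:Holder}
Every complete connected Riemannian manifold of bounded geometry is coarsely quasi-isometric to a leaf of a codimension two foliation of a closed $4$-manifold, with smooth leaves, which is transversely $\alpha$-H\"older for all $\alpha<1$.
\end{thm}

The first main theorem says that polynomial growth is the exact threshold in the Lipschitz class. Here and below, manifolds of bounded geometry are assumed to be complete and connected.

\begin{thm}\label{t:Lip}
The following properties hold for $n\ge2$:
\begin{enumerate}[{\rm(i)}]
\item Every manifold of bounded geometry and polynomial growth is coarsely quasi-isometric to a leaf of a transversely Lipschitz foliation of a closed manifold.
\item For every $g:[1,\infty)\to[1,\infty)$ with $\log g(r)/\log r\to\infty$, there is an $n$-manifold of bounded geometry and growth $O(g)$ that is not coarsely quasi-isometric to any leaf of any transversely Lipschitz compact foliated space.
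\item For every $q\ge1$, there is an $n$-manifold of bounded geometry and growth $O(r^{4q+8})$ that is not coarsely quasi-isometric to any leaf of any transversely Lipschitz compact foliated space of codimension $\le q$.
\end{enumerate}
\end{thm}

The regularity in (i) cannot be improved, by the second main theorem.

\begin{thm}\label{t:C1}
For every $n\ge2$, there is an $n$-manifold of bounded geometry and growth $O(r^2)$ that is not coarsely quasi-isometric to any leaf of any $C^1$ foliation of a closed manifold, of any dimension and codimension.
\end{thm}

Thus H\"older, Lipschitz and $C^1$ foliations have three different classes of coarse types of leaves. The above non-leaves are very far from homogeneous. A second obstruction also applies to homogeneous spaces, and passes to subspaces. It involves twin-width, a graph invariant whose finiteness is preserved by coarse quasi-isometries \cite{BGTT}. The definitions are recalled in Section~\ref{s:tww}.

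\begin{thm}\label{t:tww}
If a graph of bounded degree has a regular map to a leaf of a transversely Lipschitz compact foliated space, then it has finite twin-width.
\end{thm}

\begin{thm}\label{t:aspherical}
For every $n\ge4$, there is a closed aspherical Riemannian $n$-manifold whose universal covering has no coarse embedding in any leaf of any transversely Lipschitz compact foliated space; in particular, in any leaf of any $C^1$ foliation of a closed manifold.
\end{thm}

As in \cite{AH,Zeghib}, the examples of Theorems~\ref{t:Lip} and~\ref{t:C1} carry decorations with very many local patterns. The entropy argument says that nearby points of a leaf see the same pattern. This is false coarsely, because a leaf may wind around a compact leaf and hide all of its geometry at a microscopic transverse scale. Indeed this is how Theorem~\ref{t:Lip}-(i) is proved. Our decorations are combs, whose teeth can still be counted in every sufficiently large quotient (Section~\ref{s:foldings}). They determine, at each point of the leaf, a transverse scale below which nothing can be hidden (Section~\ref{s:scale}). At that scale the leaf resembles a sphere packing in the Lipschitz case, and an orbit of affine maps in the $C^1$ case, and both possibilities are ruled out in Section~\ref{s:nonleaves}.

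We do not obtain an intrinsic characterization of the coarse types of leaves, and $C^1$ realization under subquadratic growth is not considered.

\section{Preliminaries}

\subsection{Foliated spaces}\label{ss:fol}

The terminology of \cite[Section~2.1]{ABC} is used. Let $(X,\FF)$ be a compact foliated space of class $C^1$ along the leaves, with a continuous leafwise Riemannian metric. The leafwise distance is denoted by $d_\FF$. It is said that $X$ is \emph{transversely Lipschitz of codimension $\le q$} if it has a foliated atlas $\phi_i:U_i\to B_i\times Z_i$, with $Z_i\subset\R^q$, whose local transverse components are locally Lipschitz. The H\"older condition is defined similarly. For a $C^1$ foliation of a closed manifold, the sets $Z_i$ are open and the transverse components are $C^1$.

Fix a finite atlas of this kind, with $q\ge1$, the sets $Z_i$ bounded and the balls $B_i$ centered at $0$. Take compact sets $Z_i^0\subset Z_i$ and closed balls $B_i'\subset B_i$ centered at $0$ so that the sets $\phi_i^{-1}(B_i'\times Z_i^0)$ cover $X$. Let
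\[
Z=\bigcup_iZ_i\;,\quad Z^0=\bigcup_iZ_i^0\;,\quad Z^a=\{\,z\in Z\mid\dist(z,Z^0)\le a\,\}\;.
\]
After dilating and translating the sets $Z_i$, we can assume that their mutual distances are $>3$ and that $Z^3$ is compact. Each $z\in Z_i$ is also regarded as the point $\phi_i^{-1}(0,z)$ of $X$. Thus $Z$ carries both $|z-z'|$ and $d_\FF(z,z')$. Every point of $X$ is at uniformly bounded leafwise distance from $Z^0$.

\begin{lem}\label{l:holonomy}
For every $R>0$, there are some $\delta>0$ and a finite family $\HH$ of bi-Lipschitz holonomy transformations between open subsets of $Z$ such that:
\begin{enumerate}[{\rm(i)}]
\item $d_\FF(z,h(z))$ is bounded on the domain of each $h\in\HH$; and
\item if $z,z'\in Z^3$ and $d_\FF(z,z')\le R$, then some $h\in\HH$ is defined on the $\delta$-neighborhood of $z$ in $Z$ and satisfies $h(z)=z'$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Arzel\`a--Ascoli theorem, the leafwise paths $[0,1]\to X$ of speed $\le R+1$ with ends in $Z^3$ have compact closure in the space of leafwise paths. A path $\gamma$ in this closure is covered by a chain of charts. The corresponding holonomy transformation $h$ is bi-Lipschitz and satisfies (i) on a small neighborhood of $\gamma(0)$. Moreover $h(\gamma'(0))=\gamma'(1)$ for all $\gamma'$ in the closure that are near $\gamma$. The result follows by compactness.
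\end{proof}

In particular, the subsets of $Z^3$ with $d_\FF$-diameter $\le R$ have at most $|\HH|$ points.

\subsection{Graphs}

A graph is identified with its vertex set, equipped with the path metric. Its growth is defined by counting vertices. A manifold of bounded geometry is coarsely quasi-isometric to a connected graph of bounded degree, defined by a separated net, and this graph has polynomial growth if the manifold does. Conversely, let $G$ be a connected graph of bounded degree and $n\ge2$. Gluing holed $n$-spheres along cylinders of length $1$, in the pattern of $G$, gives an $n$-manifold of bounded geometry that is coarsely quasi-isometric to $G$ and has growth $O(g)$ if $G$ does. So it is enough to prove Theorems~\ref{t:Holder}--\ref{t:C1} for graphs.

\subsection{Forbidden patterns}

The following lemma is proved with Rosenfeld's counting method \cite{Rosenfeld}. A \emph{pattern} on a set $E$ is a condition on the values that a coloring of $E$ takes on some finite subset, its \emph{support}. It has \emph{weight} $k\ge1$ if every point $e$ of the support belongs to a subset $F$ of the support, with $|F|\ge k$, such that any coloring satisfying the condition is determined on $F$ by its values on the rest of the support.

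\begin{lem}\label{l:patterns}
Let $C\in\Z^+$. Consider a family of weighted patterns on a countable set $E$ such that each point is in the support of at most $C^k$ patterns of weight $k$, for all $k$. Then some coloring of $E$ with $4C$ colors satisfies none of them.
\end{lem}

\begin{proof}
For finite $E'\subset E$, let $N(E')$ be the number of colorings of $E'$ that avoid the patterns supported in $E'$. We show by induction on $|E'|$ that $N(E')\ge2C\,N(E'\setminus\{e\})$ for $e\in E'$. Let $N_0=N(E'\setminus\{e\})$. Among the $4CN_0$ extensions to $e$ of the colorings counted by $N_0$, those satisfying a given pattern of weight $k$ through $e$ number at most $N(E'\setminus F)\le(2C)^{1-k}N_0$. So at most $\sum_kC^k(2C)^{1-k}N_0=2CN_0$ extensions are lost. Hence $N(E')>0$ for all $E'$, and the result follows by compactness.
\end{proof}

\section{Realization}

Let $G$ be a connected graph of degree $\le\Delta$, with $\Delta\ge2$. A proper coloring of its edges gives involutions $s_1,\dots,s_k$ of the vertex set whose transpositions are the edges of $G$. The next proof uses Klee's extension trick \cite{Klee}.

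\begin{lem}\label{l:suspension}
Let $\xi:G\to\R^p$ be a bounded injection such that the maps $\xi s_i\xi^{-1}$ are Lipschitz (respectively, $\alpha$-H\"older for all $\alpha<1$). Then $G$ is coarsely quasi-isometric to a leaf of a foliation of codimension $2p$ of a closed $(2p+2)$-manifold, with smooth leaves and that transverse regularity.
\end{lem}

\begin{proof}
After rescaling, $\xi(G)$ is contained in a small ball around $0$ in $T^p=\R^p/\Z^p$. The map $\xi s_i\xi^{-1}$ has a concave modulus of continuity, of the form $Ct$ or $\inf_\alpha C_\alpha t^\alpha$. By McShane's formula, it extends to a map $F_i:T^p\to\R^p$ with a multiple of the same modulus. Let $\psi_i$ be the homeomorphism of $T^p\times T^p$ obtained by applying successively
\[
(x,y)\mapsto(x,y+F_i(x))\;,\quad(x,y)\mapsto(x-F_i(y),y)\;,\quad(x,y)\mapsto(y,x)\;.
\]
Both $\psi_i$ and its inverse have the required regularity. Since $s_i$ is an involution, $\psi_i(\xi(u),0)=(\xi(s_iu),0)$. Take a closed oriented surface of genus $k$, with standard generators $a_i,b_i$ of its fundamental group, and suspend the action $a_i\mapsto\psi_i$, $b_i\mapsto\mathrm{id}$. The leaf through $\xi(G)\times\{0\}$ is coarsely quasi-isometric to the Schreier graph of this orbit, which is $G$ up to loops and multiple edges.
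\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Holder}]
Let $|u|$ denote the distance from $u$ to a base vertex, and let $r_R=4^{-(R+1)^2}$. Let $\xi$ send the sphere of radius $R$ injectively to the points $r_R(1+i\Delta^{-R})$, $0\le i<\Delta^R$. For $u\ne u'$ and $R=\min\{|u|,|u'|\}$, we have
\[
|\xi(u)-\xi(u')|\ge r_R\Delta^{-R}/2\;,\quad|\xi(s_iu)-\xi(s_iu')|\le2r_{R-1}\;.
\]
For each $\alpha<1$, the quotient $r_{R-1}/(r_R\Delta^{-R})^\alpha$ is bounded. So Lemma~\ref{l:suspension} applies with $p=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Lip}-{\rm(i)}]
Krauthgamer and Lee \cite{KL} proved that a graph of polynomial growth has an injection into some $\Z^p$ sending adjacent vertices to points at $\ell^\infty$-distance $1$. The dimension $p$ depends only on the growth bound, so infinite graphs are covered by compactness. Thus we can assume that $G\subset\Z^p+(1/2,0,\dots,0)$ and $|s_ix-x|\le\sqrt p$. With $L=1+2\sqrt p$, it follows that $|s_ix-s_iy|\le L|x-y|$ and $|x|\le L|s_ix|$. The inversion $\xi(x)=x/|x|^2$ is bounded on $G$ and satisfies $|\xi(x)-\xi(y)|=|x-y|/(|x|\,|y|)$. So every $\xi s_i\xi^{-1}$ is $L^3$-Lipschitz, and Lemma~\ref{l:suspension} applies.
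\end{proof}

\section{Test graphs}\label{s:test}

Fix integers $m\ge2$ and $P\ge1$, and let $Q_R=\{0,\dots,R-1\}^m$. The following is a quantitative version of the aperiodic colorings of \cite{ABT}.

\begin{lem}\label{l:tau}
For some $N=N(m,P)$, there is a function $\tau:\Z^m\to\{4,8,\dots,N\}$ such that:
\begin{enumerate}[{\rm(i)}]
\item $\tau(v)=\tau(v')$ implies $v-v'\in P\Z^m$; and
\item if $R\ge1$ and $0<|u|_\infty\le2^{R^m}$, then, for every $v$, there is some $w\in Q_R$ with $\tau(v+w)\ne\tau(v+u+w)$.
\end{enumerate}
\end{lem}

\begin{proof}
For each triple $(R,u,v)$ as in (ii), consider the pattern ``$c(v+w)=c(v+u+w)$ for all $w\in Q_R$''. These $k=R^m$ equalities form a forest on the support. Given a point $e$ of the support, remove a point different from $e$ from each tree. This leaves $k$ points, including $e$, whose colors are determined by the removed ones. So the pattern has weight $k$. Each point is in at most $2k(2^{k+1}+1)^m$ patterns of this weight. Take the coloring $c$ given by Lemma~\ref{l:patterns}, and let $\tau(v)$ encode the pair $(v\bmod P,c(v))$.
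\end{proof}

Let $Y$ be the cubic graph with vertex set $\Z^m\times\Z/2m\Z$, where $(v,i)$ is joined to $(v,i+1)$ for all $i$, and to $(v+e_i,i+m)$ for $1\le i\le m$. The vertex $(v,0)$ is called \emph{marked}, and is denoted by $v$. Take an integer $s\ge N$, and set
\[
\ell=s^{N+2}\;,\quad\lambda=(m+2)\ell\;.
\]

\begin{defn}
A \emph{test graph} with parameters $(m,P,s)$ is obtained as follows from $Y$ and any $\tau$ as in Lemma~\ref{l:tau}. Each edge of $Y$ is subdivided into a path of length $\ell$, called a \emph{long edge}. A \emph{comb} is attached at every marked vertex $v$. It consists of a path of length $\tau(v)s$ starting at $v$ and, for $1\le i\le\tau(v)$, a path of length $s^{i+1}$, the $i$th \emph{tooth}, starting at the point of the first path at distance $is$ from $v$. The free ends of the teeth are called \emph{tips}.
\end{defn}

Pointed limits of test graphs with fixed parameters are again test graphs. The following properties are elementary.
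\begin{enumerate}[(a)]
\item Each comb has at most $\ell$ vertices and lies within distance $a:=2s^{N+1}$ of its marked vertex.
\item A ball of radius $<\ell/2$ meets at most three long edges and at most one comb.
\item Every vertex is within distance $(m+1)\ell$ of a marked vertex. Moreover $d(v,v\pm e_i)\le(m+1)\ell$ and $d(v,v')\ge\ell\,|v-v'|_1$.
\item For some $C_m$ depending only on $m$, a ball of radius $r\ge1$ has at most $4r+1$ vertices if $r<s/2$, at most $C_mr^2$ if $r<\ell/2$, and at most $C_mr^m/\ell$ if $r\ge\ell/2$.
\end{enumerate}
For $K\in\Z^+$, a test graph is called \emph{$K$-wide} if $P\ge20K^2m$ and $s\ge C(K)N$. Here $C(K)\ge20K^2$ is a constant, depending only on $K$, that is large enough for the proof of Proposition~\ref{p:comb}.

\begin{lem}\label{l:propagation}
In a $K$-wide test graph, let $y_0$ be a vertex with $d(y_0,v+u)<\ell/2$. Suppose that, for each monotone lattice path $v=v_0,\dots,v_k$ in $v+Q_R$, there are vertices $y_1,\dots,y_k$ such that $d(y_i,y_{i+1})\le K\lambda$, and each of $y_0,\dots,y_k$ is at distance $<\ell/2$ from a marked vertex $v_i'$ with $\tau(v_i')=\tau(v_i)$. Then $u=0$ or $|u|_\infty>2^{R^m}$.
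\end{lem}

\begin{proof}
The vectors $u_i=v_i'-v_i$ are in $P\Z^m$, and $u_0=u$. By (c), $|u_{i+1}-u_i|_1\le K(m+2)+2<P$. So $u_i=u$ for all $i$. Hence $\tau(v+w)=\tau(v+u+w)$ for all $w\in Q_R$, and Lemma~\ref{l:tau}-(ii) applies.
\end{proof}

Our non-leaves are assembled from a sequence of test graphs $G_j$, with parameters satisfying $P_j=jm_j$, $s_j\ge jN_j$ and $\ell_j\ge2\ell_{j-1}$. Join each $G_j$ by one edge to a ray, at a point that is $\ell_j$ units beyond the point used for $G_{j-1}$. Let $G$ be the resulting graph, which has degree $\le5$. For each $K$, all but finitely many $G_j$ are $K$-wide.

\begin{lem}\label{l:growth}
If $m_j=m$ for all $j$, then $G$ has growth $O(r^m)$. If $m_j=j+1$ and $g$ is as in Theorem~\ref{t:Lip}-{\rm(ii)}, then the numbers $s_j$ can be chosen so that $G$ has growth $O(g)$.
\end{lem}

\begin{proof}
A ball of radius $r$ meets each $G_j$ inside a ball of radius $r$ of $G_j$. If it meets more than one $G_j$, then it only meets those with $\ell_j\le2r$. So the first assertion follows from (d), since $\sum_j1/\ell_j<\infty$. The second one follows in the same way if $s_j$ is so large that $C_{m_j}r^{m_j}\le2^{-j}g(r)$ for $r\ge s_j/2$.
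\end{proof}

\section{Foldings of test graphs}\label{s:foldings}

When a set $W$ is equipped with a map $\pi$ to a graph, its points are located by their images. Thus $d(x,y)$ means $d(\pi(x),\pi(y))$, a point is said to lie in a comb if its image does, and so on.

\begin{defn}
A \emph{$K$-folding} of a possibly disconnected graph consists of a set $W$, a map $\pi$ from $W$ to the graph, and an equivalence relation $\approx$ on $W$, such that every vertex is within distance $K$ of $\pi(W)$ and, for all $t\in\Z^+$,
\begin{equation}\label{lift}
x\approx y\;,\ d(x,x')\le t\quad\Longrightarrow\quad\exists\,y'\approx x'\ \text{with}\ d(y,y')\le Kt\;.
\end{equation}
A $K$-folding is \emph{nondegenerate} over a component that is a test graph if there are points $z$ and $z'$ in that component such that no point equivalent to $z$ is within distance
\[
D:=4K^2\ell
\]
of $z'$.
\end{defn}

\begin{prop}\label{p:comb}
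Consider a $K$-folding of a disjoint union of $K$-wide test graphs with the same parameters. Suppose that $x\approx y$, that the folding is nondegenerate over the component of $x$, and that $d(x,v)\le K$ for a marked vertex $v$. Then $d(y,v')<\ell/2$ for a marked vertex $v'$ with $\tau(v')=\tau(v)$.
\end{prop}

\begin{proof}
Take $z$ and $z'$ as in the definition. If both of their classes came within distance $2K\ell$ of $x$, then \eqref{lift} would give a point equivalent to $z$ within distance $D$ of $z'$. So one of these classes, $o$, has no point within distance $2K\ell$ of $x$. By \eqref{lift}, it has no point within distance $2\ell$ of $y$. Only the long edges and combs at distance $<\ell/2$ from $x$ or $y$ will be considered, and they contain no point of $o$.

Let $H$ be the graph whose vertices are the classes, two of them being adjacent if they have representatives at distance $\le2K+1$. Let $f(w)$ be the distance in $H$ from the class of $w$ to $o$, and call it the \emph{height} of $w$. It is finite on the components of $x$ and $y$. The classes of $w$ and $w'$ are at distance $\le d(w,w')+1$ in $H$, and therefore
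\begin{equation}\label{fLip}
|f(w)-f(w')|\le d(w,w')+1\;.
\end{equation}
By \eqref{lift}, every path of $H$ starting at the class of $w$ lifts to a sequence that starts at $w$ and has steps of length $\le K_1:=K(2K+1)$. The lift of a shortest path to $o$ is called a \emph{descent} from $w$. The height decreases by $1$ at each of its steps.

Let $K_2=K_1(K_1+2)$. Say that $w$ is a \emph{peak} if no class at distance $\le10K_2$ in $H$ from its class has greater height. The height and the property of being a peak depend only on the class. Two peaks at distance $<10K_2$ have the same height.

\begin{claim}\label{cl:descent}
A descent that starts at distance $>K_2$ from a peak $w$ never comes within distance $K_1$ of $w$.
\end{claim}

Otherwise it does so at some step $i\ge K_1+2$. By \eqref{fLip}, the point reached at step $i-K_1-2$ is higher than $w$. Its class is at distance $\le2K_1+3$ from that of $w$ in $H$, which is a contradiction.

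\begin{claim}\label{cl:edge}
All peaks in a long edge have the same height.
\end{claim}

If two of them were at distance $\ge10K_2$, there would be a point between them at distance $>K_2$ from both. A descent from this point has to leave the long edge, so it comes within distance $K_1$ of one of the two peaks. This contradicts Claim~\ref{cl:descent}.

\begin{claim}\label{cl:comb}
The peaks in a comb with $k$ teeth have exactly $k$ different heights.
\end{claim}

Let $w$ be a peak in the comb, and take a tip whose path to the marked vertex passes through $\pi(w)$. If this tip were at distance $>K_2+K$ from $w$, a descent from a point within distance $K$ of the tip would contradict Claim~\ref{cl:descent}. So every peak in the comb is within distance $K_2+K$ of a tip, and there are at most $k$ heights.

Conversely, let $b$ be a point within distance $K$ of the marked vertex of the comb, and let $w_i$ be a point of maximal height in the $i$th tooth. A descent from a point within distance $K$ of its tip must come within distance $K_1$ of its base, and this takes at least $(s^{i+1}-K-K_1)/K_1$ steps. The base is within distance $Ns+K$ of $b$. Using \eqref{fLip} and $s\ge C(K)N$, we get
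\[
\frac{s^{i+1}}{2K_1}\le f(w_i)-f(b)\le2s^{i+1}\;.
\]
So the heights $f(w_i)$ are all different. By \eqref{fLip} again, $w_i$ is at distance $>10K_1K_2$ from the base of its tooth. Hence every class at distance $\le10K_2$ in $H$ from the class of $w_i$ has a representative in that tooth. Thus $w_i$ is a peak, which proves Claim~\ref{cl:comb}.

Now, there are peaks of $\tau(v)\ge4$ different heights within distance $2a$ of $x$. By \eqref{lift}, the same holds within distance $2Ka$ of $y$. Note that $4K^2a<\ell/2$. By (b) and Claims~\ref{cl:edge} and~\ref{cl:comb}, the ball of radius $2Ka$ around $y$ meets the comb of a marked vertex $v'$, and $\tau(v)\le\tau(v')+3$. In particular, $d(y,v')\le3Ka$. The peaks of this comb are within distance $4Ka$ of $y$, and so they are equivalent to peaks within distance $4K^2a$ of $x$. Therefore $\tau(v')\le\tau(v)+3$. Both numbers are multiples of $4$, so they are equal.
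\end{proof}

\section{The transverse scale of a leaf}\label{s:scale}

Let $G$ be one of the graphs assembled in Section~\ref{s:test}. Suppose that it is coarsely quasi-isometric to a leaf $L$ of a compact foliated space that is transversely Lipschitz of codimension $\le q$. With the notation of Section~\ref{ss:fol}, let $V_a=L\cap Z^a\subset\R^q$ and $V=V_3$. Take a coarse quasi-isometry $\pi:(V,d_\FF)\to G$, and write $d(x,y)=d(\pi(x),\pi(y))$ as before. Subsets of $V$ with a given $d$-diameter have bounded cardinality.

Every vertex of $G$ is within some distance $K_0$ of $\pi(V_0)$. Apply Lemma~\ref{l:holonomy} with $R$ so large that $d(x,y)\le2K_0+1$ implies $d_\FF(x,y)\le R$. Choose an integer $K\ge K_0$ such that $d(y,h(y))\le K$ whenever $h\in\HH$ and $y,h(y)\in V$. If $d(x,x')\le t$, with $t\in\Z^+$, then following a geodesic of $G$ gives
\begin{equation}\label{chain}
x'=h_t\cdots h_1(x)\;,
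\end{equation}
where the intermediate points are in $V_0$, and each $h_i\in\HH$ is defined on the $\delta$-neighborhood of the point to which it is applied. The same maps can be applied to points close to $x$. Thus, for some $\Lambda\ge2$, the following holds for all $x,y\in V$ and $x'\in V_2$:
\begin{equation}\label{shadow}
d(x,x')\le t\;,\ |x-y|\le\Lambda^{-t}\quad\Longrightarrow\quad\exists\,y'\in V\ \text{with}\ d(y,y')\le Kt\;,\ |x'-y'|\le\Lambda^t|x-y|\;.
\end{equation}

Fix any $j$ such that $G_j$ is $K$-wide, and drop the index $j$ from its parameters. From now on, all points lie in $G_j$. A property is said to hold \emph{far out} if it holds outside some bounded subset of $G_j$. This subset may depend on auxiliary numbers, like $r$ and $t$ below, but the constants will not. For each marked vertex $v$, choose $x_v\in V_0$ with $d(x_v,v)\le K$.

Fix a nonprincipal ultrafilter on the positive integers, along which all limits are taken. Let $x_\nu\in V_1$ be a sequence that leaves every bounded subset of $G_j$, and let $0<\delta_\nu\to0$. The pointed graphs $(G,\pi(x_\nu))$ converge to a test graph. Let $W$ be the set of sequences $w=(w_\nu)$ in $V$ with $d(w_\nu,x_\nu)$ bounded and $\lim\dist(w_\nu,Z^0)\le1$, identified when they agree almost everywhere. Declare
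\[
w\approx w'\quad\Longleftrightarrow\quad\lim|w_\nu-w'_\nu|/\delta_\nu=0\;.
\]
By \eqref{shadow}, this is a $K$-folding of the limit test graph, called the \emph{limit folding} at $x_\nu$ with scales $\delta_\nu$. Given two base sequences, the same formula defines a $K$-folding of the disjoint union of the two limits.

\begin{defn}
Let $T=D+4K\lambda$. The \emph{transverse scale} at a point $x\in V_1$ is
\[
\rho(x)=\max_{z\in V_0,\ d(x,z)\le T}\ \ \min_{y\in V,\ d(y,z)\le D}|x-y|\;.
\]
\end{defn}

The function $\rho$ is bounded. It is positive because $z$ can be taken with $d(x,z)>D$. By its definition, the limit folding at $x_\nu$ is nondegenerate if $\delta_\nu=O(\rho(x_\nu))$.

\begin{lem}\label{l:rho}
There are $C,\epsilon>0$ such that the following properties hold far out:
\begin{enumerate}[{\rm(i)}]
\item If $x,x'\in V_1$ and $d(x,x')\le T+D$, then $\rho(x')\le C\rho(x)$.
\item If $y\in V$ and $|x_v-y|\le\epsilon\rho(x_v)$, then $d(y,v')<\ell/2$ for a marked vertex $v'$ with $\tau(v')=\tau(v)$.
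\end{enumerate}
\end{lem}

\begin{proof}
If (ii) fails, there are counterexamples $v_\nu$, $y_\nu$ leaving every bounded set, with $|x_{v_\nu}-y_\nu|/\rho(x_{v_\nu})\to0$. Take the limit folding at both sequences, with scales $\delta_\nu=(|x_{v_\nu}-y_\nu|\,\rho(x_{v_\nu}))^{1/2}$. The two base points are equivalent, and the folding is nondegenerate over the first component. This contradicts Proposition~\ref{p:comb}.

If (i) fails, there are counterexamples $x_\nu$, $x'_\nu$ leaving every bounded set, with $\rho(x'_\nu)/\rho(x_\nu)\to\infty$. Take the limit folding at $x=(x_\nu)$ with scales $\delta_\nu=(\rho(x_\nu)\rho(x'_\nu))^{1/2}$. It is nondegenerate because $\delta_\nu\le\rho(x'_\nu)$. On the other hand, $\rho(x_\nu)/\delta_\nu\to0$. Using points $z_\nu\in V_0$ with $T-2K\le d(x_\nu,z_\nu)\le T$ in the definition of $\rho(x_\nu)$, we find some $y\approx x$ with
\[
3K\lambda<T-D-2K\le d(x,y)\le T+D\;.
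\]
Take a marked vertex $v$ and a point $x''\in W$ with $d(x'',v)\le K$ and $d(x,x'')\le\lambda$. By \eqref{lift}, there is some $y''\approx x''$ with $d(y,y'')\le K\lambda$. Proposition~\ref{p:comb} gives a marked vertex $v'$ with $d(y'',v')<\ell/2$ and $v'-v\in P\Z^m$. The distances $d(v,v')$ and $d(x,y)$ differ by at most $3K\lambda$. Hence $0<d(v,v')\le T+D+3K\lambda<P\ell$, which contradicts (c).
\end{proof}

\begin{prop}\label{p:separation}
There is some $c>0$ such that, for every $r$, the following holds far out. If $x,y\in V_1$ and $3K\lambda<d(x,y)\le r$, then
\[
|x-y|\ge c\,r^{-1/q}\rho(x)\;.
\]
\end{prop}

\begin{proof}
Let $R$ be the least positive integer with $2^{R^m}\ge r$. Suppose that $|x-y|\le\Lambda_1^{-R}\rho(x)$, for a large constant $\Lambda_1$. Take $v$ with $d(x,x_v)\le\lambda$, and use \eqref{shadow} to get $y_0$ with $d(y,y_0)\le K\lambda$ and $|x_v-y_0|\le\Lambda^\lambda|x-y|$.

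Let $v=v_0,\dots,v_k$ be a monotone lattice path in $v+Q_R$; thus $k\le mR$. Repeated use of \eqref{shadow} and Lemma~\ref{l:rho}-(i) gives points $y_i$ with $d(y_i,y_{i+1})\le K\lambda$ and
\[
|x_{v_i}-y_i|\le\Lambda^{\lambda(i+1)}|x-y|\;,\quad\rho(x_{v_i})\ge C^{-(i+1)}\rho(x)\;.
\]
If $\Lambda_1$ is large enough, independently of $r$, then the hypotheses of \eqref{shadow} and of Lemma~\ref{l:rho}-(ii) hold at every step. So Lemma~\ref{l:propagation} applies, with $v+u$ the marked vertex near $y_0$. But $d(v,v+u)$ and $d(x,y)$ differ by at most $3K\lambda$, giving $0<|u|_\infty\le2r/\ell\le2^{R^m}$. This is a contradiction.

Therefore $|x-y|>\Lambda_1^{-R}\rho(x)$. Finally, $\Lambda_1^R=O(r^{1/q})$ because $R=O((\log r)^{1/m})$ and $m\ge2$.
\end{proof}

\begin{cor}\label{c:small}
For each $\eta>0$, a cube of side $r$ in $\Z^m$ that is far out contains only $O(r)$ vertices $v$ with $\rho(x_v)>\eta$.
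\end{cor}

\begin{proof}
The corresponding points $x_v$ lie in the bounded set $Z^3\subset\R^q$. Each of them is at Euclidean distance $\ge c'\eta\,r^{-1/q}$ from all but a bounded number of the others, for some $c'>0$.
\end{proof}

\section{Non-leaves of slow growth}\label{s:nonleaves}

We continue with the assumptions and notation of Section~\ref{s:scale}.

\subsection{The Lipschitz case}

The next argument is inspired by the theorem of Benjamini and Schramm that $\Z^{q+1}$ cannot be sphere packed in $\R^q$ \cite{BS}.

\begin{prop}\label{p:dimension}
We have $m<4q+8$.
\end{prop}

\begin{proof}
Suppose that $m\ge4q+8$. The letter $C$ will denote various constants independent of $t$ and $v$. Given $t$, let $v$ be a marked vertex far out, and let $S_0=v,S_1,\dots,S_t$ be the simple random walk on $\Z^m$. Recall that $S_i$ takes each value with probability $\le Ci^{-m/2}$.

Define random points $X_i\in V$ as follows, starting with $X_0=x_v$. If $X_i\in V_1$ and $d(X_i,x_{S_i})\le D$, then $d(X_i,x_{S_{i+1}})\le T$. So, by the definition of $\rho$, we can choose $X_{i+1}$ with
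\[
d(X_{i+1},x_{S_{i+1}})\le D\;,\quad|X_{i+1}-X_i|\le\rho(X_i)\;.
\]
The process is stopped at the first index $\theta$ with $X_\theta\notin V_1$, and $\theta=\infty$ if there is none. For $z\in V_1$, let
\[
\mu(z)=|z-x_v|+\rho(x_v)+\rho(z)\;,\quad\sigma(z)=\rho(z)/\mu(z)\le1\;.
\]
Set $\sigma_i=\sigma(X_i)$ if $i<\theta$, and $\sigma_i=0$ otherwise. Lemma~\ref{l:rho}-(i) gives
\begin{equation}\label{mu}
\mu(X_{i+1})\le(1+C\sigma_i)\,\mu(X_i)\quad\text{if $i+1<\theta$}\;.
\end{equation}

\begin{claim}\label{cl:expectation}
The expectation of $\sigma_i$ is at most $Ci^{-2}$ for $1\le i\le t$.
\end{claim}

If $\sigma_i\ge i^{-2}$, then $X_i$ belongs to the set $A_i$ of points $z\in V_1$ with
\[
d(z,x_v)\le Ci\;,\quad\rho(x_v)\le\mu(z)\le C^i\rho(x_v)\;,\quad\sigma(z)\ge i^{-2}\;.
\]
Split $A_i$ into $O(i)$ parts of the form $\{\,b\le\mu<2b\,\}$. Each part lies in a Euclidean ball of radius $2b$, and $\rho\ge bi^{-2}$ on it. By Proposition~\ref{p:separation}, it has $O(i^{2q+1})$ points. So $|A_i|\le Ci^{2q+2}$. Since $X_i$ is at bounded distance from $S_i$, the probability that $X_i\in A_i$ is at most $Ci^{2q+2-m/2}\le Ci^{-2}$. This proves the claim.

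By Claim~\ref{cl:expectation} and Markov's inequality, with probability $\ge3/4$ we have $\sum_{i\le t}\sigma_i\le C$ and $\sigma_t\le Ct^{-2}$. On this event, \eqref{mu} gives a constant $C_1$ with $\mu(X_i)\le C_1\rho(x_v)$ for all $i\le t$ with $i<\theta$. Suppose that $\rho(x_v)\le\eta:=1/C_1$. Then $\theta>t$, because otherwise $1<|X_\theta-x_v|\le\mu(X_{\theta-1})\le1$. Hence, on the same event,
\[
\rho(x_{S_t})\le C\rho(X_t)=C\sigma_t\,\mu(X_t)\le Ct^{-2}\rho(x_v)\;.
\]
Fix $t$ so large that the last factor $Ct^{-2}$ is $<1$. We have shown that $\rho(x_{S_t})<\rho(x_v)$ with probability $\ge3/4$, for every $v$ far out with $\rho(x_v)\le\eta$.

Now choose $v$ uniformly at random in a cube $\Omega$ of side $r$ that is far out. By Corollary~\ref{c:small}, the probability that $S_t\in\Omega$ and $\rho(x_{S_t})<\rho(x_v)$ is at least $3/4-o(1)$ as $r\to\infty$. But the transition probabilities of the walk are symmetric, so this probability is at most $1/2$.
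\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Lip}-{\rm(ii),(iii)}]
For (ii), take $m_j=j+1$. For (iii), take $m_j=4q+8$. By Lemma~\ref{l:growth}, $G$ can be chosen with the required growth. If it were coarsely quasi-isometric to a leaf of the stated kind, then Proposition~\ref{p:dimension} would fail for large $j$.
\end{proof}

\subsection{The $C^1$ case}

Here the holonomy is linearized by rescaling, as in Thurston's stability theorem \cite{Thurston}.

\begin{proof}[Proof of Theorem~\ref{t:C1}]
Take $m_j=2$ for all $j$, so that $G$ has growth $O(r^2)$. Suppose that $L$ is a leaf of a $C^1$ foliation. Then $Z$ is open in $\R^q$ and the maps of $\HH$ are $C^1$. By Corollary~\ref{c:small}, there are points $x_\nu\in V_0$, leaving every bounded subset of $G_j$, with $\delta_\nu:=\rho(x_\nu)\to0$. Let $W$ be the limit folding at $x=(x_\nu)$ with these scales. Let $W_0\subset W$ consist of the sequences in $V_0$.

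By Lemma~\ref{l:rho}-(i), $\rho(w_\nu)/\delta_\nu$ has a finite positive limit for every $w\in W$ with $w_\nu\in V_1$. In particular:
\begin{itemize}
\item[$(*)$] for every $w\in W_0$, there is some $z$ with $d(w,z)\le T$ such that no point equivalent to $w$ is within distance $D$ of $z$.
\end{itemize}

Say that $w$ and $w'$ are in the same \emph{cluster} if $\lim|w_\nu-w'_\nu|/\delta_\nu<\infty$. Choose a point $b$ in each cluster, and define on that cluster the coordinate
\[
\zeta(w)=\lim(w_\nu-b_\nu)/\delta_\nu\in\R^q\;.
\]
Two points are equivalent just when they have the same cluster and the same coordinate.

Suppose that $h\in\HH$ is defined on the $\delta$-neighborhoods of the points $w_\nu$, for some $w\in W$, and that $(h(w_\nu))\in W$. Then $h$ defines a map from the whole cluster of $w$ to another cluster, which will be called an \emph{arrow}. Since $h$ is $C^1$, this arrow is affine in the coordinates $\zeta$, with linear part $Dh(\lim w_\nu)$. Each arrow moves points a distance $\le K$. By \eqref{chain}, two points at distance $\le t$ are related by a composite of $t$ arrows.

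\begin{claim}
There are finitely many clusters.
\end{claim}

Let $y$ be in the cluster of $x$, and let $z\in W_0$ with $d(y,z)\le T$. By the definition of $\rho(y_\nu)$, the cluster of $x$ has a point within distance $D$ of $z$. Moving $z$ along paths, it follows that this holds for all $z\in W_0$. So any $w\in W$ is the image of a point in the cluster of $x$ by a composite of $D+K$ arrows. Applying that composite to $x$, we see that the cluster of $w$ has a point within distance $K(D+K)$ of $x$. There are finitely many such points, which proves the claim.

Two points $w$ and $w'$ of the same cluster are called \emph{$R$-similar} if
\[
\alpha(w)\approx\beta(w)\quad\Longleftrightarrow\quad\alpha(w')\approx\beta(w')
\]
for all composites $\alpha$ and $\beta$ of at most $R$ arrows starting at that cluster. There are $e^{O(R)}$ pairs $(\alpha,\beta)$. Each of them defines a possibly empty affine subspace in the coordinate $\zeta$. The family of these subspaces that contain a given point is determined by its intersection, which is already the intersection of at most $q$ of them. So there are only $e^{O(R)}$ classes of $R$-similarity.

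\begin{claim}\label{cl:similar}
There is some $R_1$ with the following property. If $w\in W_0$ is within distance $K$ of a marked vertex $v$, and $w'$ is $R_1$-similar to $w$, then $d(w',v')<\ell/2$ for a marked vertex $v'$ with $\tau(v')=\tau(v)$.
\end{claim}

Otherwise take a counterexample $(w^k,w'^k)$ for $R_1=k$, for every $k$. Pass to the pointed limits of $W$ at $w^k$ and at $w'^k$, keeping $\pi$, the relation $\approx$, the clusters and the arrows. This is possible because balls of a given radius have bounded cardinality. We get two pointed foldings of test graphs, with base points $w$ and $w'$ that are $R$-similar for all $R$. So the assignment $\alpha(w)\mapsto\alpha(w')$ defines a bijection between their sets of classes that commutes with the arrows. Identifying classes by this bijection gives an equivalence relation on the disjoint union. It satisfies \eqref{lift}, by the above properties of the arrows, and it is nondegenerate over the first component by $(*)$. This contradicts Proposition~\ref{p:comb}, and proves the claim.

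For each marked vertex $v$ of the limit test graph, choose $w_v\in W_0$ within distance $K$ of $v$. The square $\{0,\dots,2^{R^2}\}^2$ has more than $4^{R^2}$ points. So, for large $R$, it contains distinct vertices $v$ and $v+u$ such that $w_v$ and $w_{v+u}$ are $(R_1+2R\lambda)$-similar. Given a monotone lattice path $v_0,\dots,v_k$ in $v+Q_R$ starting at $v$, join each $w_{v_i}$ to $w_{v_{i+1}}$ by $\lambda$ arrows, and apply the same arrows starting from $y_0=w_{v+u}$. This gives points $y_i$ with $d(y_i,y_{i+1})\le K\lambda$, and each $y_i$ is $R_1$-similar to $w_{v_i}$. By Claim~\ref{cl:similar}, Lemma~\ref{l:propagation} applies. It contradicts $0<|u|_\infty\le2^{R^2}$.
\end{proof}

\section{Twin-width and universal coverings}\label{s:tww}

Let $\mathcal R$ be a relation on a totally ordered set. A \emph{$k$-grid} in $\mathcal R$ is a family of pairs $(x_{ab},y_{ab})\in\mathcal R$, $1\le a,b\le k$, such that $x_{ab}<x_{a'b'}$ if $a<a'$, and $y_{ab}<y_{a'b'}$ if $b<b'$. A graph of bounded degree has \emph{finite twin-width} if, for some $k$ and some total order of its vertices, its adjacency relation has no $k$-grid. This is equivalent to the usual definition \cite{BGTT}.

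A map from a graph to a metric space is \emph{regular} if adjacent vertices have images at uniformly bounded distance and, for each $r$, the preimages of the balls of radius $r$ have uniformly bounded cardinality. The composite of a regular map and a coarse embedding is regular.

\begin{lem}\label{l:grid}
Let $\mathcal R$ be a relation on a bounded set $E\subset\R^p$, contained in the union of the graphs of $J$ partial maps that are $L$-bi-Lipschitz for the maximum norm. Then $E$ has a total order for which $\mathcal R$ has no $k$-grid with $k>2J(2^p+1)(L+2)^p$.
\end{lem}

\begin{proof}
Assume that $E\subset[0,1)^p$, and let $B=2^p$. Interleaving the binary digits of the coordinates gives an injection $\kappa:[0,1)^p\to[0,1)$. It matches the half-open dyadic cubes of side $2^{-i}$ with the half-open $B$-adic intervals of length $B^{-i}$. Order $E$ by $\kappa$.

Given a $k$-grid, let $I_a$ be the convex hull of $\{\kappa(x_{ab})\}_b$, and let $I'_b$ be that of $\{\kappa(y_{ab})\}_a$. The intervals of each family are pairwise disjoint. By symmetry, we can assume that the shortest of all these intervals is some $I_a$. If it is a point, then $k\le J$. Otherwise take $i$ with $B^{-i-1}<|I_a|\le B^{-i}$. The points $x_{a1},\dots,x_{ak}$ lie in at most two dyadic cubes of side $2^{-i}$. So $y_{a1},\dots,y_{ak}$ lie in at most $2J(L+2)^p$ such cubes. The corresponding intervals of length $B^{-i}$ together meet every $I'_b$. Each of them meets at most $B+1$ of the intervals $I'_b$, since these are disjoint and longer than $B^{-i-1}$.
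\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:tww}]
After moving it a bounded distance, the regular map $f$ takes values in $Z^0$. Its fibers have at most $k_0$ points, for some $k_0$. Numbering the points of each fiber, we identify the graph with a subset of $Z^0\times\{1,\dots,k_0\}\subset\R^{q+1}$. By Lemma~\ref{l:holonomy}, the adjacency relation is covered by finitely many bi-Lipschitz maps of the form $(z,i)\mapsto(h(z),i')$. So Lemma~\ref{l:grid} applies.
\end{proof}

\begin{rem}
Theorems~\ref{t:tww} and~\ref{t:aspherical} also hold for codimension one foliations of closed manifolds that are only transversely continuous. In that case the maps $h$ can be taken to be monotone, and $Z^0\times\{1,\dots,k_0\}$ is ordered lexicographically. A monotone map contains at most $2k-1$ pairs of a $k$-grid, which bounds $k$. Thus the codimension in Theorem~\ref{t:Holder} is optimal.
\end{rem}

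Finitely presented groups of infinite twin-width were found by Bonnet, Geniet, Tessera and Thomass\'e \cite{BGTT}, by combining a counting argument with Osajda's small cancellation labellings \cite{Osajda}. We need an aspherical presentation, so a short version of their construction is included.

\begin{prop}\label{p:group}
There is a finitely generated group $\Gamma$ with a recursive aspherical presentation whose Cayley graph has infinite twin-width.
\end{prop}

\begin{proof}
For even $l\ge2$, let $\nu=6^{6l+2}$. Three injections $\sigma_1,\sigma_2,\sigma_3:\{1,\dots,\nu/2\}\to\{1,\dots,\nu\}$ define a graph of degree $\le6$, with an oriented edge of \emph{type} $i$ from $u$ to $\sigma_i(u)$. Choose the values $\sigma_i(u)$ one at a time, avoiding the previous values of $\sigma_i$ and the vertices within distance $6l$ of $u$. There are always at least $\nu/4$ choices. So at least $(\nu/4)^{3\nu/2}$ triples give graphs of girth $>6l$.

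By the Marcus--Tardos theorem \cite{MT}, there is some $c_k$ such that at most $c_k^\nu$ partial injections of an ordered set of $\nu$ points have no $k$-grid. So at most $\nu!\,c_k^{3\nu}$ triples give graphs that have no $k$-grid in some order. This is less than $(\nu/4)^{3\nu/2}$ for large $l$. Hence an exhaustive search produces even numbers $l_1<l_2<\cdots$ and graphs $\Theta_j$ of this kind, with girth $>6l_j$, such that $\Theta_j$ has a $j$-grid in every order.

Each edge will be labelled by its type and a color. Then edges with the same label have different sources and different targets, and a reduced path is determined by its initial vertex and its sequence of signed types. Given the labels of $\Theta_1,\dots,\Theta_{j-1}$, forbid the following patterns on the edges of $\Theta_j$:
\begin{itemize}
\item two given distinct reduced paths of length $l_j$, with the same signed types, have the same label;
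\item a given reduced path of length $l_i$, $i<j$, has the same label as a given path in $\Theta_i$ with the same signed types.
\end{itemize}
The second pattern has weight $l_i$. In the first one, corresponding edges of the two paths are distinct, so the equalities split at least $l_j$ edges into classes of size $\ge2$. Thus it has weight $l_j/2$. For each length $l$, an edge is involved in at most $4l\cdot5^l\,6^{6l+2}$ patterns. So Lemma~\ref{l:patterns} gives the colors, from a finite set independent of $j$. They can also be found by exhaustive search.

A reduced path in $\Theta_j$ whose label also occurs elsewhere in $\Theta=\bigsqcup_j\Theta_j$ has length $<l_j$. So $\Theta$ satisfies the graphical $C'(1/6)$ condition. Let $\Gamma$ be generated by the labels, with relators the cyclically reduced words read on free bases of the fundamental groups of the components of $\Theta$. This presentation is recursive, because the relators coming from $\Theta_j$ are longer than $6l_j$. By \cite{Gruber}, the $C'(1/6)$ condition implies that the presentation complex is aspherical and that every component of $\Theta$ injects into the Cayley graph. In particular, $\Gamma$ is infinite. Translating components apart, we see that its Cayley graph contains every $\Theta_j$. So it has infinite twin-width.
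\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:aspherical}]
By a theorem of Sapir \cite{Sapir}, a finitely generated group with a recursive aspherical presentation embeds in a group with a finite aspherical presentation. By the reflection trick of Davis, the latter embeds in the fundamental group of a closed aspherical Riemannian $n$-manifold, for every $n\ge4$ (see \cite{Sapir} and \cite[Chapter~11]{Davis}). Let $M$ be such a manifold for the group $\Gamma$ of Proposition~\ref{p:group}. An orbit map from the Cayley graph of $\Gamma$ to $\widetilde M$ is regular. So a coarse embedding of $\widetilde M$ in a leaf would contradict Theorem~\ref{t:tww}.
\end{proof}

\end{document}
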